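\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rb}{\overline{\mathbb{R}}{}^d}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\id}{\mathbf{id}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dH}{\,{\rm d}\mathcal{H}^{d-1}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\numberwithin{equation}{section}

\begin{document}

\title[Griffith fracture under the Ciarlet-Ne\v{c}as condition]{The small-strain $\Gamma$-limit of Griffith fracture energies under the Ciarlet-Ne\v{c}as condition}
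\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49J45, 74B20, 74G65, 74R10}
\keywords{Non-interpenetration, Griffith fracture, linearization, Ciarlet-Ne\v{c}as condition, $\Gamma$-convergence, calibration}

\begin{abstract}
We compute, in every dimension $d\ge2$, the small-strain $\Gamma$-limit of frame-indifferent Griffith energies under the Ciarlet-Ne\v{c}as condition. It is a linearized Griffith energy with an explicit surface density. A crack whose jump points into the opposite lip at an angle $\alpha$ costs $\cos\alpha+\sqrt3\sin\alpha$ times the toughness if $\alpha\le\pi/3$, and twice the toughness otherwise. This confirms the anisotropic surface term conjectured by Almi, Davoli, and Friedrich, and shows that it does not depend on the amplitude of the jump. We also prove compactness and convergence of almost minimizers. No second-gradient term is needed, so that we obtain the linearization of Griffith energies for simple materials in all dimensions as well. The proof uses an approximate chain rule for logarithmic cut-offs of the displacement, a nonlocal calibration, and a nonlinear Korn-Poincar\'e inequality for small cracks.
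\end{abstract}
\maketitle

\section{Introduction}

Linearized fracture mechanics is meant to describe brittle solids under small loads, and its justification from finite-strain models is a basic problem in the mathematics of materials. The requirement that matter does not overlap makes this passage delicate, since it concerns the deformation as a whole. In this paper we determine what remains of this requirement in the small-strain limit.

In the variational theory of fracture \cite{FM}, a deformation $y$ of a body $\Omega\subset\R^d$, with strains of order $\eps$, has the energy
\begin{equation}\label{eq:intro}
\frac1{\eps^2}\int_\Omega W(\nabla y)\dx+\kappa\Hd(J_y).
\end{equation}
Here $W$ is a frame-indifferent density, $J_y$ is the crack, and $\kappa>0$ is the toughness. Overlaps are excluded by the condition of {\sc Ciarlet} and {\sc Ne\v{c}as} \cite{CN}, which was extended to discontinuous deformations in \cite{GP} and used for crack growth in \cite{DML}. Its formal linearization for $y=\id+\eps u$ is the contact condition $[u]\cdot\nu_u\ge0$ on $J_u$.

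We first recall what is known without the constraint. For elastic bodies, linearization by $\Gamma$-convergence goes back to \cite{DNP}. For \eqref{eq:intro} it was achieved in the plane by {\sc Friedrich} \cite{F17}, by means of the rigidity result in \cite{FS}. For $d\ge3$ it was obtained in \cite{F20} after adding a second-gradient term to the energy. Such a term is also present in the planar evolutionary result \cite{FSS}.

The constrained problem was studied by {\sc Almi}, {\sc Davoli}, and {\sc Friedrich} \cite{ADF}, for $d=2$ and with the second-gradient term. They showed that the contact condition may fail in the limit, because material can be cut out along a crack and moved away. They proved that it does hold if the energies converge to the Griffith energy of the limit, and that each displacement satisfying it is attained in this way. They conjectured that the $\Gamma$-limit contains an additional anisotropic surface term, possibly depending on the orientation and the amplitude of the jump. The identification of this term and the convergence of minimizers were left open, and we are not aware of later progress on either question.

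We answer both questions. For a jump $a\ne0$ across a crack with unit normal $\nu$, define the \emph{penetration angle} $\alpha=\arcsin\big((a\cdot\nu)^-/|a|\big)\in[0,\frac\pi2]$, and set
\begin{equation}\label{eq:g}
g(a,\nu):=\begin{cases}\cos\alpha+\sqrt3\sin\alpha&\text{if }\alpha\le\pi/3,\\ 2&\text{if }\alpha\ge\pi/3.\end{cases}
\end{equation}
Thus $1\le g\le2$, and $g=1$ exactly when $a\cdot\nu\ge0$. The following is a simplified form of Theorem~\ref{th:main} and Corollary~\ref{cor:min}.

\begin{theorem}\label{th:meta1}
Let $d\ge2$. Under the Ciarlet-Ne\v{c}as condition the energies \eqref{eq:intro}, with or without the second-gradient term, $\Gamma$-converge to
\[
\int_\Omega\tfrac12D^2W(\Id)e(u):e(u)\dx+\kappa\int_{J_u}g([u],\nu_u)\dH .
\]
Up to subsequences, almost minimizers of boundary value problems converge to minimizers of the limit.
\end{theorem}

Displacements are allowed to take the value $\infty$ on parts of the body that break off and move away, and $g=1$ on the boundary of these parts. The results of \cite{ADF} describe the case $g([u],\nu_u)=1$, and we recover them in all dimensions, see Theorem~\ref{th:contact} and Remark~\ref{rem:ADF}. Our proof also applies when the constraint is dropped, see Theorem~\ref{th:free}.

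\begin{theorem}\label{th:meta2}
In every dimension $d\ge2$, the unconstrained energies \eqref{eq:intro} $\Gamma$-converge to the linearized Griffith energy, without any second-gradient term.
\end{theorem}

Formula \eqref{eq:g} has a simple explanation. A facet that does not penetrate costs $1$. Any other facet can be opened by ejecting a thin layer, as in \cite{ADF}, at cost $2$. For $\alpha<\pi/3$ it is cheaper to use a sawtooth that alternates between sliding facets and ejected facets with penetration angle $\pi/3$.

The difficulty is to show that nothing is cheaper. The constraint is nonlocal on the scale $\eps$, and the piecewise Korn inequality \cite{F18}, on which \cite{ADF} relies, is known only in the plane. We do not decompose the body into rigid pieces. Instead we test with gradient fields $\nabla\Phi(u_\eps)$, as done in the linear setting in \cite{FPS}. For convex $\Phi$, the nonlinear part of the strain has a sign, and this controls the rotations. It follows that logarithmic cut-offs of $u_\eps$ behave almost like characteristic functions that jump only on the crack. We combine these cut-offs into a paired calibration in the spirit of \cite{LM}, whose vector fields depend on the deformation through an average on the scale $\eps$. The same estimates give a nonlinear analogue, in measure, of the Korn-Poincar\'e inequality of \cite{CCF}, from which compactness follows.

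The paper is structured as follows. Section~\ref{sec:pre} fixes notation and states the results we quote. Section~\ref{sec:res} contains the setting and the main results. The blow-up around jump points is analyzed in Section~\ref{sec:blow}. Compactness, the lower bound, and the upper bound are proved in Sections~\ref{sec:comp}, \ref{sec:low}, and \ref{sec:up}, respectively.

\section{Preliminaries and notation}\label{sec:pre}

\subsection{Basic notation}
We write $|E|$ for the Lebesgue measure of $E$, $\partial^*E$ for its essential boundary, and $\Per(E;U)=\Hd(\partial^*E\cap U)$. The ball of radius $r$ about the origin is $B_r$, and $\omega_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. Matrices carry the Frobenius norm, and $s^\pm=\max\{\pm s,0\}$. A \emph{rigid motion} is a map $Rx+b$ with $R\in SO(d)$. An \emph{infinitesimal rigid motion} is an affine map with skew gradient. On affine maps, the $L^2$- and $L^\infty$-norms over a subset of a cube $Q$ of measure at least $|Q|/2$ are equivalent to those over $Q$, uniformly in the subset.

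We equip $\Rb=\R^d\cup\{\infty\}$ with the chordal metric $\sigma$. Convergence in measure of $\Rb$-valued maps on a bounded set is induced by the distance ${\rm d}(u,v)=\int\sigma(u,v)\dx$.

\subsection{Function spaces}
Let $U\subset\R^d$ be open and bounded. We refer to \cite{AFP} and \cite[Section~2]{DFT} for the space $GSBV^2(U)$ of maps $y\in GSBV(U;\R^d)$ with $\nabla y\in L^2$ and $\Hd(J_y)<\infty$. As in \cite{F20}, $GSBV^2_2(U)$ consists of those $y$ for which $\nabla y$ is also of class $GSBV^2$.

We use two standard facts on $y\in GSBV^2(U)$. First, if $X\in C^1(\R^d;\R^m)$ and $DX$ are bounded, then $X(y)\in SBV$, $\nabla(X(y))=DX(y)\nabla y$, and $J_{X(y)}\subset J_y$ up to an $\Hd$-null set. Second, by slicing, for every $z\in\R^d$ we have
\begin{equation}\label{eq:slice}
\big|\{x\colon [x,x+z]\subset U,\ [x,x+z]\cap J_y\ne\emptyset\}\big|\le|z|\,\Hd(J_y),
\end{equation}
and on almost every other segment $[x,x+z]\subset U$ the map $y$ is absolutely continuous with derivative $\nabla y\,z$.

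The space $GSBD^2(U)$ of \cite{DM} consists of the maps $u\in GSBD(U)$ with $e(u)\in L^2$ and $\Hd(J_u)<\infty$. Following \cite{CF}, we let $GSBD^2_\infty(U)$ be the set of maps $u\colon U\to\Rb$ such that $V_u:=\{u=\infty\}$ has finite perimeter and $u^\circ\in GSBD^2(U)$, where $u^\circ$ equals $u$ off $V_u$ and $0$ on $V_u$. We set
\[
e(u):=e(u^\circ),\qquad J_u:=J_{u^\circ}\cup(\partial^*V_u\cap U),\qquad [u]:=\infty\ \text{ on }\partial^*V_u .
\]
By \cite[Theorem~5.2]{DM}, at $\Hd$-a.e.\ point of $J_u$ the map $u$ has two different one-sided approximate limits in $\Rb$.

\begin{theorem}[Compactness, {\cite[Theorem~1.1]{CC21}}]\label{th:CC}
If $\|e(u_k)\|_{L^2}+\Hd(J_{u_k})$ is bounded for a sequence $(u_k)_k\subset GSBD^2(U)$, then a subsequence converges in measure to some $u\in GSBD^2_\infty(U)$, and $e(u_k)\rightharpoonup e(u)$ in $L^2(U\setminus V_u)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~5.1 and Corollary~5.2]{CCS}}]\label{th:CCS}
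Let $U$ be Lipschitz, $u\in GSBD^2(U)$, and $\eta>0$. There are a finite union $\Gamma$ of compact $C^1$ hypersurfaces, a finite union of cubes $\tilde\omega$, and a set $\hat\omega$, with $\Hd(\partial^*\tilde\omega)+\Hd(\partial^*\hat\omega)<\eta$, such that outside $\tilde\omega\cup\hat\omega$ the map $u$ coincides with a function in $W^{1,2}(U\setminus(\Gamma\cup\overline{\tilde\omega});\R^d)$. Moreover, $u$ is approximately differentiable a.e.
\end{theorem}

\begin{theorem}[Density, {\cite[Theorem~3.1]{CT}}]\label{th:CT}
Let $U$ be Lipschitz and $w\in SBV^2(U;\R^d)\cap L^\infty$. There are uniformly bounded $w_k\in SBV^2(U;\R^d)$ with the following properties. The closure of $J_{w_k}$ in $U$ is the intersection of $U$ with finitely many $(d-1)$-simplices, $\Hd(U\cap\overline{J_{w_k}}\setminus J_{w_k})=0$, and $w_k\in W^{2,\infty}(U\setminus\overline{J_{w_k}})$. Moreover, $w_k\to w$ in $L^1$, $\nabla w_k\to\nabla w$ in $L^2$, and
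\[
\limsup_{k\to\infty}\int_{\overline{U'}\cap J_{w_k}}\phi(x,w_k^+,w_k^-,\nu_{w_k})\dH\le\int_{\overline{U'}\cap J_w}\phi(x,w^+,w^-,\nu_w)\dH
\]
for all open $U'\Subset U$ and all upper semicontinuous $\phi\ge0$ with $\phi(x,a,b,\nu)=\phi(x,b,a,-\nu)$.
\end{theorem}

\subsection{A rigidity estimate in $BV$}
The next lemma is a standard combination of Lipschitz truncation with the rigidity estimate of \cite{FJM}; see \cite{CGP} for related results.

\begin{lemma}\label{lem:BV}
Let $Q$ be a cube and $z\in BV(Q;\R^d)$. There are a rigid motion $\rho$ and a set $\omega\subset Q$ such that
\[
|\omega|+\int_{Q\setminus\omega}\big(|\nabla z-\nabla\rho|^2+|z-\rho|^2\big)\dx\le C_Q\Big(\int_Q\dist^2(\nabla z,SO(d))\dx+|D^sz|(Q)\Big).
\]
\end{lemma}
\begin{proof}
Let $\omega$ be the set where the maximal function of $|Dz|$ exceeds $4\sqrt d$. The weak $L^1$-estimate gives $|\omega|\le C\int_{\{|\nabla z|>2\sqrt d\}}|\nabla z|\dx+C|D^sz|(Q)$, and this is controlled by the right-hand side above. On $Q\setminus\omega$, the map $z$ agrees a.e.\ with a $C$-Lipschitz map $\hat z$ on $Q$, see \cite[proof of Theorem~5.34]{AFP}. Hence $\int_Q\dist^2(\nabla\hat z,SO(d))\dx\le\int_Q\dist^2(\nabla z,SO(d))\dx+C|\omega|$. We conclude by applying \cite[Theorem~3.1]{FJM} and Poincar\'e's inequality to $\hat z$.
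\end{proof}

\section{Setting and main results}\label{sec:res}

\subsection{Ciarlet-Ne\v{c}as and contact conditions}
Let $[y(U)]$ be the image under $y$ of its set of points of approximate differentiability.

\begin{definition}[\cite{GP}]
A map $y\in GSBV^2(U)$ satisfies the \emph{Ciarlet-Ne\v{c}as condition} (CN) if $\det\nabla y>0$ a.e.\ and $\int_U\det\nabla y\dx\le|[y(U)]|$. A map $u\in GSBD^2(U)$ satisfies the \emph{contact condition} (CC) if $[u]\cdot\nu_u\ge0$ holds $\Hd$-a.e.\ on $J_u$.
\end{definition}

If $\det\nabla y>0$ a.e., the area formula shows that (CN) is equivalent to a.e.\ injectivity \cite[Proposition~2.5]{GP}, and also to
\begin{equation}\label{eq:CN}
\int_{y^{-1}(Z)}\det\nabla y\dx\le|Z|\qquad\text{for all Borel sets }Z\subset\R^d.
\end{equation}
In particular, (CN) is preserved by restriction, translation, and rescaling.

\subsection{From nonlinear to linear Griffith models}
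Let $\Omega\subset\Omega'\subset\R^d$ be bounded Lipschitz domains. A datum $h\in W^{2,\infty}(\Omega';\R^d)$ is imposed on $\Omega_D:=\Omega'\setminus\overline\Omega$. We assume that the edge of the Dirichlet boundary $\partial_D\Omega:=\Omega'\cap\partial\Omega$ is negligible:
\begin{equation}\label{eq:edge}
\Hd(N)=0,\qquad\text{where }N:=\overline{\partial_D\Omega}\setminus\partial_D\Omega=\overline{\Omega_D}\cap\overline\Omega\cap\partial\Omega'.
\end{equation}
This is used only for the upper bound. It is implied by the geometric conditions of \cite{ADF,F20}, whose star-shapedness requirement we do not need.

Let $W\colon\R^{d\times d}\to[0,\infty]$ be Borel and $C^2$ near $\Id$, with $W(\Id)=0$ and
\[
W(RF)=W(F),\qquad W(F)\ge c\dist^2(F,SO(d))\qquad\text{for all }R\in SO(d),\ F\in\R^{d\times d},
\]
where $c>0$. The form $\mathcal Q(F):=D^2W(\Id)F:F$ is nonnegative and depends only on $\sym F$. Fix $\kappa>0$ and $\beta<1$. For $y\in GSBV^2(\Omega')$ we set
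\[
\mathcal F_\eps(y):=\frac1{\eps^2}\int_{\Omega'}W(\nabla y)\dx+\kappa\Hd(J_y),\qquad
\mathcal E_\eps(y):=\mathcal F_\eps(y)+\frac1{\eps^{2\beta}}\int_{\Omega'}|\nabla^2y|^2\dx,
\]
with $\mathcal E_\eps(y):=\infty$ unless $y\in GSBV^2_2(\Omega')$ and $\Hd(J_{\nabla y}\setminus J_y)=0$. Thus $\mathcal E_\eps$ is the energy of \cite{ADF,F20}, and $\mathcal F_\eps\le\mathcal E_\eps$. The admissible classes are
\begin{gather*}
\mathcal S_\eps:=\{y\in GSBV^2(\Omega')\colon y=\id+\eps h\text{ on }\Omega_D\},\qquad
\mathcal S^{\rm CN}_\eps:=\{y\in\mathcal S_\eps\colon y\text{ satisfies (CN)}\},\\
\mathcal S_0:=\{u\in GSBD^2_\infty(\Omega')\colon u=h\text{ on }\Omega_D\}.
\end{gather*}
We write $y_\eps\to u$ if $(y_\eps-\id)/\eps\to u$ in measure as $\Rb$-valued maps, along a given sequence $\eps\to0$. The set $V_u$ plays the role of the set $E_u$ of \cite{ADF}.

We complete \eqref{eq:g} by $g(\infty,\nu):=1$ and $g(0,\nu):=2$. The second convention only serves to make $g$ upper semicontinuous on $\R^d\times\mathbb S^{d-1}$. The limiting energy is
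\[
\mathcal E(u):=\int_{\Omega'}\tfrac12\mathcal Q(e(u))\dx+\kappa\int_{J_u}g([u],\nu_u)\dH,\qquad u\in\mathcal S_0 .
\]

\begin{theorem}[$\Gamma$-limit under the Ciarlet-Ne\v{c}as condition]\label{th:main}
Let $d\ge2$.
\begin{itemize}
\item[(i)] If $y_\eps\in\mathcal S_\eps$ and $\sup_\eps\mathcal F_\eps(y_\eps)<\infty$, then $y_\eps\to u$ along a subsequence, for some $u\in\mathcal S_0$.
\item[(ii)] If $y_\eps\in\mathcal S_\eps^{\rm CN}$ and $y_\eps\to u\in\mathcal S_0$, then $\liminf_{\eps\to0}\mathcal F_\eps(y_\eps)\ge\mathcal E(u)$.
\item[(iii)] For each $u\in\mathcal S_0$ there are $y_\eps\in\mathcal S^{\rm CN}_\eps$ with $y_\eps\to u$ and $\mathcal E_\eps(y_\eps)\to\mathcal E(u)$.
\end{itemize}
\end{theorem}

Since $\mathcal F_\eps\le\mathcal E_\eps$, both families have the $\Gamma$-limit $\mathcal E$. The fundamental theorem of $\Gamma$-convergence now gives the following.

\begin{corollary}[Minimization problems]\label{cor:min}
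The infima of $\mathcal F_\eps$ and of $\mathcal E_\eps$ over $\mathcal S^{\rm CN}_\eps$ converge to $\min_{\mathcal S_0}\mathcal E$. Every sequence in $\mathcal S_\eps^{\rm CN}$ that attains one of these infima up to $o(1)$ has a subsequence converging to a minimizer of $\mathcal E$.
\end{corollary}

\begin{theorem}[Simple materials without constraint]\label{th:free}
Theorem~\ref{th:main} and Corollary~\ref{cor:min} remain true if $\mathcal S_\eps^{\rm CN}$, $\mathcal E_\eps$, and $g$ are replaced by $\mathcal S_\eps$, $\mathcal F_\eps$, and $1$.
\end{theorem}

In contrast to \cite{F17,F20}, our notion of convergence does not record the strain inside $V_u$. For almost minimizers nothing is lost, since by the proof of (ii) their elastic energy in $V_u$ tends to zero.

Our last result extends \cite[Theorem~3.6]{ADF} to all dimensions.

\begin{theorem}[From Ciarlet-Ne\v{c}as to contact condition]\label{th:contact}
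Let $U\subset\R^d$ be open and bounded, and let $y_\eps=\id+\eps u_\eps\in GSBV^2(U)$ satisfy {\rm(CN)}. Suppose that $u_\eps\to u\in GSBD^2(U)$ in measure, that $\eps\|\nabla u_\eps\|_{L^2}^2\to0$, and that
\[
\|e(u_\eps)\|^2_{L^2}+\Hd(J_{u_\eps})\to\|e(u)\|^2_{L^2}+\Hd(J_u).
\]
Then $u$ satisfies {\rm(CC)}.
\end{theorem}

\begin{rem}\label{rem:ADF}
By Theorem~\ref{th:main}, a finite $u\in\mathcal S_0$ satisfies (CC) if and only if it is the limit of a sequence in $\mathcal S^{\rm CN}_\eps$ whose energies converge to its Griffith energy. In \cite[Example~3.5]{ADF} one has $\alpha=\pi/2$ and the cost per unit length is $2$, so that this construction is optimal. The construction in \cite[Example~3.7]{ADF} costs $\frac32+2\tan\alpha$, which is more than $g$.
\end{rem}

\section{Structural results for the blow-up around jump points}\label{sec:blow}

The following notation is used in Sections~\ref{sec:blow}--\ref{sec:low}. Given $y\in GSBV^2(U)$ and $t>0$, let $R(x)\in SO(d)$ be a measurable choice of a rotation nearest to $\nabla y(x)$, and set
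\[
v:=\frac{y-\id}t,\qquad A:=R-\Id,\qquad G:=\nabla y-R,\qquad f:=|G|=\dist(\nabla y,SO(d)).
\]
For sequences $(y_n,t_n)$ we write $v_n,R_n,A_n,G_n,f_n$. We have
\begin{equation}\label{eq:alg}
t\nabla v=A+G,\qquad\sym A=-\tfrac12A^TA,\qquad|A\xi|^2\le\tfrac12|A|^2\quad\text{for }|\xi|=1.
\end{equation}
The last inequality holds because the nonzero eigenvalues of $A^TA=2\Id-R-R^T$ have even multiplicity.

Let $\Phi\in C^2(\R^d)$ have bounded first and second derivatives, and let $\varphi\in C^1_c(U)$. The absolutely continuous part of $\Div(\nabla\Phi(v))$ is $D^2\Phi(v):\sym\nabla v$. Integrating by parts, we find
\begin{equation}\label{eq:id}
\int_U\nabla\Phi(v)\cdot\nabla\varphi\dx+\int_{J_y}\varphi\,[\nabla\Phi(v)]\cdot\nu_y\dH=\frac1t\int_U\varphi\,D^2\Phi(v):\big(\tfrac12A^TA-G\big)\dx .
\end{equation}

\begin{lemma}[Control of rotations]\label{lem:rot}
Let $U'\Subset U$ be open. There is $C=C(d,U',U)$ such that for all $c\in\R^d$ and $\delta>0$, with $S:=\{|v-c|>\delta/2\}$,
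\[
\frac1t\int_{U'\cap\{|v-c|\ge\delta\}}\frac{|A|^2}{|v-c|}\dx\le C\Big(|S|+\Hd(J_y)+\frac1{\delta t}\int_Sf\dx\Big).
\]
\end{lemma}
\begin{proof}
Let $\gamma$ be convex and $C^2$, with $\gamma=0$ on $[0,\delta/2]$, $\gamma'=1$ on $[\delta,\infty)$, and $\gamma''\le C/\delta$. Put $\Phi(p)=\gamma(r)$, where $r=|p-c|$, and let $\hat p=(p-c)/r$. Then $|\nabla\Phi|\le1$, $|D^2\Phi|\le C/\delta$, and both vanish for $r\le\delta/2$. By \eqref{eq:alg},
\[
D^2\Phi:A^TA=\gamma''|A\hat p|^2+\frac{\gamma'}r\big(|A|^2-|A\hat p|^2\big)\ge\frac{\gamma'}{2r}|A|^2 .
\]
Now use \eqref{eq:id} with $0\le\varphi\le1$ and $\varphi=1$ on $U'$.
\end{proof}

Fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. For $\eta\in(0,1)$ and $\delta>0$ let
\[
\psi_{\eta,\delta}(r):=\chi\big(\eta\log(r/\delta)\big),\qquad\delta':=\delta e^{-1/\eta}.
\]
This function equals $1$ on $[0,\delta']$, vanishes on $[\delta,\infty)$, and satisfies $r|\psi_{\eta,\delta}'|+r^2|\psi_{\eta,\delta}''|\le C\eta$.

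\begin{lemma}[Approximate chain rule]\label{lem:chain}
Let $U'\Subset U$ be open, $c\in\R^d$, and $w:=\psi_{\eta,\delta}(|v-c|)$. For every $X\in C^1_c(U';\R^d)$ with $|X|\le1$,
\begin{multline*}
\Big|\int_Uw\Div X\dx+\int_{J_y}[w]\,X\cdot\nu_y\dH\Big|\\
\le C\eta\Big(1+\Hd(J_y)+\int_{\{|v-c|\le\delta\}}|\nabla X|\dx+\frac1{\delta't}\int_Uf\dx\Big),
\end{multline*}
where $C=C(d,U',U)$.
\end{lemma}
\begin{proof}
Let $r=|p-c|$ and $\Phi_i(p)=\psi_{\eta,\delta}(r)(p-c)_i$. Then
\[
|\nabla\Phi_i-\psi_{\eta,\delta}(r)e_i|\le C\eta,\qquad|D^2\Phi_i|\le C\eta/r,
\]
and both left-hand sides vanish unless $\delta'\le r\le\delta$. Apply \eqref{eq:id} with $\Phi=\Phi_i$ and $\varphi=X_i$, and sum over $i$. The term containing $A^TA$ is bounded by Lemma~\ref{lem:rot} with $\delta'$ in place of $\delta$.
\end{proof}

We come to the main estimate of the paper.

\begin{proposition}\label{prop:cell}
Let $\nu\in\mathbb S^{d-1}$, $B^\pm:=B_1\cap\{\pm x\cdot\nu>0\}$, $a^-\in\R^d$, and $a^+\in\Rb\setminus\{a^-\}$. Let $y_n\in GSBV^2(B_1)$ and $t_n\to0$ satisfy
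\[
v_n\to a^\pm\ \text{ in measure on }B^\pm,\qquad\frac1{t_n}\int_{B_1}f_n\dx\to0 .
\]
Then $\liminf_n\Hd(J_{y_n})\ge\omega_{d-1}$. If all $y_n$ satisfy {\rm(CN)}, then
\[
\liminf_{n\to\infty}\Hd(J_{y_n})\ge\omega_{d-1}\,g(a^+-a^-,\nu).
\]
\end{proposition}

\begin{proof}
We may assume that $\Hd(J_{y_n})$ is bounded. Let $\Pi:=B_1\cap\nu^\perp$. Fix $\varphi\in C_c^\infty(B_1;[0,1])$ and concentric balls $U_0\Subset U_1\Subset U_2\Subset B_1$ with $\supp\varphi\subset U_0$. We denote by $C_*$ constants that do not depend on $\delta$, $\eta$, and $n$. All estimates hold for $n$ large, depending on $\delta$ and $\eta$, and we drop the index $n$.

\step{Step 1: The isotropic bound.}
Let $\delta<|a^+-a^-|$ and $w^-:=\psi_{\eta,\delta}(|v-a^-|)$. Then $w^-\to\chi_{B^-}$ in $L^1$ and $|[w^-]|\le1$. Lemma~\ref{lem:chain} with $X=\varphi\nu$ gives
\[
\liminf_n\Hd(J_y)\ge\int_\Pi\varphi\dH-C_*\eta .
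\]
Letting $\eta\to0$ and $\varphi\uparrow1$ proves the first claim.

It remains to treat the case in which (CN) holds, $a:=a^+-a^-$ is finite, and $a\cdot\nu<0$. Translating $y$ and multiplying $t$ by a constant, we may assume that $a^-=0$ and $|a|=1$. We set $E^\pm_\delta:=\{|v-a^\pm|\le\delta\}$.

\step{Step 2: A translation estimate.}
We claim that for every $\delta>0$ and all $|z|<\dist(U_1,\partial U_2)$,
\begin{equation}\label{eq:trans}
\big|\{x\in U_1\colon x\in E^\pm_\delta,\ x+z\notin E^\pm_{2\delta}\}\big|\le C_*\Big(|z|+\frac{|z|^2}{\delta t}\Big).
\end{equation}
Let $T:=U_2\cap\{\delta\le|v-a^\pm|\le2\delta\}$. Lemma~\ref{lem:rot} yields $\int_T|A|^2\dx\le C_*\delta t$. By \eqref{eq:slice}, we may discard the points $x$ for which $[x,x+z]$ meets $J_y$. For almost every remaining $x$ in the set in \eqref{eq:trans}, the function $|v-a^\pm|$ passes continuously from $\delta$ to $2\delta$ along the segment. Hence
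\[
|z|\int_0^1\big((|A|+f)\chi_T\big)(x+sz)\,{\rm d}s\ge\delta t .
\]
By Chebyshev's inequality, these points have measure at most
\[
\frac{4|z|^2}{(\delta t)^2}\int_T|A|^2\dx+\frac{2|z|}{\delta t}\int_{B_1}f\dx .
\]
Since $\int f\dx=o(t)$, this gives \eqref{eq:trans}.

\step{Step 3: An overlap estimate.}
This is the only step that uses (CN). We claim that for $\delta<\frac14$,
\begin{equation}\label{eq:over}
\big|\{x\in U_0\colon x\in E^-_\delta,\ x-ta\in E^+_\delta\}\big|\le C_*\delta t .
\end{equation}
Choose $L=L(d)$ with $(1+4/L)^d\le\frac65$, and cover $U_0$ by grid cubes $q$ of side $r:=L\delta t$. Call $q$ \emph{full} if both $q\cap E^-_{2\delta}$ and $(q-ta)\cap E^+_{2\delta}$ have measure at least $\frac9{10}r^d$.

If $q$ is full, these two sets are disjoint, so their union $S_q$ has measure at least $\frac95r^d$. The map $y=\id+tv$ sends $S_q$ into the $2\delta t$-neighborhood of $q$. Thus $\int_{S_q}\det\nabla y\dx\le\frac65r^d$ by \eqref{eq:CN}. As $\det\nabla y>0$, we have $\det\nabla y\ge1-Cf$ a.e., and therefore $r^d\le C\int_{S_q}f\dx$. Each point lies in at most two of the sets $S_q$. So the full cubes have total volume at most $C\int f\dx=o(t)$.

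If $|q\setminus E^-_{2\delta}|>r^d/10$, then
\[
|q\cap E_\delta^-|\le10r^{-d}\,\big|\{(x,x')\in q\times q\colon x\in E^-_\delta,\ x'\notin E^-_{2\delta}\}\big| .
\]
We sum over these cubes and integrate \eqref{eq:trans} over $|z|\le\sqrt d\,r$. The result is at most $C_*(r+r^2/(\delta t))\le C_*\delta t$. For the other cubes that are not full, the same argument bounds the sum of $|(q-ta)\cap E^+_\delta|$. This proves \eqref{eq:over}.

\step{Step 4: An upstream average.}
Fix $\delta<\frac18$. Let $k$ be a standard mollifier supported in $B_{\delta t}$, let $p:=\chi_{E^+_{2\delta}}$, and define on $U_0$
\[
\Theta(x):=\int_0^1(k*p)(x-sta)\,{\rm d}s .
\]
Then $\Theta$ is smooth, $0\le\Theta\le1$, and $\Theta\to\chi_{B^+}$ in $L^1(U_0)$. With $E:=(E^+_\delta\cup E^-_\delta)\cap\supp\varphi$, we claim that
\begin{equation}\label{eq:Theta}
\int_E(\partial_a\Theta)^-\dx\le C_*\delta,\qquad\int_E|\nabla\Theta|\dx\le\frac{C_*}{\delta^2}.
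\end{equation}
We have $t\,\partial_a\Theta(x)=(k*p)(x)-(k*p)(x-ta)$. On $E^+_\delta$ we use
\[
t(\partial_a\Theta)^-(x)\le\int k(z)\big(1-p(x-z)\big)\,{\rm d}z,
\]
whose integral over $E\cap E^+_\delta$ is at most $C_*\delta t$ by \eqref{eq:trans}. On $E^-_\delta$ we use
\[
t(\partial_a\Theta)^-(x)\le\int k(z)\,p(x-z-ta)\,{\rm d}z .
\]
For fixed $|z|\le\delta t$, the points $x\in E\cap E^-_\delta$ with $x-z\notin E^-_{2\delta}$ have measure at most $C_*\delta t$ by \eqref{eq:trans}. Those with $x-z\in E^-_{2\delta}$ and $p(x-z-ta)=1$ have measure at most $C_*\delta t$ by \eqref{eq:over}, applied with $2\delta$. This gives the first inequality in \eqref{eq:Theta}.

For the second one, write
\[
\nabla\Theta(x)=\int_0^1\!\!\int\nabla k(z)\big(p(x-z-sta)-p(x)\big)\,{\rm d}z\,{\rm d}s .
\]
If $x\in E^\pm_\delta$ and $p(x')\ne p(x)$, then $x'\notin E^\pm_{2\delta}$. By \eqref{eq:trans}, for fixed $z$ and $s$ the difference in the integrand is nonzero on a subset of $E$ of measure at most $C_*t/\delta$. Since $\|\nabla k\|_{L^1}\le C/(\delta t)$, the claim follows.

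\step{Step 5: The calibration.}
Write $\nu=\cos\alpha\,\tau-\sin\alpha\,a$, where $\alpha$ is the penetration angle and $\tau\perp a$ is a unit vector. Set
\[
(\mu,\lambda):=(1,\sqrt3)\ \text{ if }\alpha\le\tfrac\pi3,\qquad(\mu,\lambda):=(2\cos\alpha,2\sin\alpha)\ \text{ if }\alpha>\tfrac\pi3 .
\]
In both cases $0\le\mu\le1$ and $\mu^2+\lambda^2=4$, and $\xi:=\mu\tau-\lambda a$ satisfies $\xi\cdot\nu=g(a,\nu)$. Define
\[
\xi^\pm:=\pm\frac\mu2\tau-\frac\lambda2(2\Theta-1)a,\qquad w^\pm:=\psi_{\eta,\delta}(|v-a^\pm|),\qquad Y:=w^+\xi^++w^-\xi^- .
\]
The fields $\xi^\pm$ are smooth, with $|\xi^\pm|\le1$ and $|\xi^+-\xi^-|\le1$. As $w^\pm\ge0$ and $w^++w^-\le1$, both traces of $Y$ at $x$ lie in the triangle with vertices $0,\xi^+(x),\xi^-(x)$. This triangle has diameter at most $1$, so
\begin{equation}\label{eq:jumpY}
|[Y]|\le1\qquad\Hd\text{-a.e.\ on }J_y\cap U_0 .
\end{equation}
Moreover, $\Div\xi^\pm=-\lambda\partial_a\Theta$, and $Y\to\pm\xi/2$ in $L^1(U_0\cap B^\pm)$. In particular,
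\[
\int Y\cdot\nabla\varphi\dx\to-g(a,\nu)\int_\Pi\varphi\dH .
\]
We apply Lemma~\ref{lem:chain} to $w^\pm$ with $X=\varphi\xi^\pm$ and add the two estimates. By the second inequality in \eqref{eq:Theta},
\[
\int_{J_y}\varphi\,[Y]\cdot\nu_y\dH\ge-\int Y\cdot\nabla\varphi\dx+\lambda\int\varphi\,(w^++w^-)\,\partial_a\Theta\dx-\frac{C_*\eta}{\delta^2}.
\]
Together with \eqref{eq:jumpY} and the first inequality in \eqref{eq:Theta}, this yields
\[
\liminf_n\Hd(J_y)\ge g(a,\nu)\int_\Pi\varphi\dH-C_*\delta-\frac{C_*\eta}{\delta^2}.
\]
We let $\eta\to0$, then $\delta\to0$, and finally $\varphi\uparrow1$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}(i)}\label{sec:comp}

We first show that the quadratic term in \eqref{eq:id} disappears when the cracks do.

\begin{lemma}\label{lem:strain}
Let $Q$ be a cube, $y_n\in GSBV^2(Q)$, and $t_n\to0$. Assume that $\Hd(J_{y_n})\to0$, that $G_n/t_n\rightharpoonup\mathsf G$ in $L^2(Q)$, and that $v_n\to v\in L^\infty(Q;\R^d)$ in measure. Then $\sym Dv=\sym\mathsf G$ in the sense of distributions.
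\end{lemma}
\begin{proof}
Fix a cube $Q'\Subset Q$ and $K>2\|v\|_{L^\infty}$. The sets $\{|v_n|>K/2\}$ have vanishing measure, and $f_n/t_n$ is bounded in $L^2$. Hence Lemma~\ref{lem:rot} gives
\begin{equation}\label{eq:ann}
\int_{Q'\cap\{K\le|v_n|\le2K\}}|A_n|^2\dx=o(t_n).
\end{equation}
Let $T\in C^1_c(B_{2K};\R^d)$ be the identity on $B_K$, and let $z_n:=\id+t_nT(v_n)$. Then
\[
\dist(\nabla z_n,SO(d))\le Cf_n+C|A_n|\chi_{\{K\le|v_n|\le2K\}},\qquad|D^sz_n|(Q)\le Ct_n\Hd(J_{y_n}).
\]
By \eqref{eq:ann} and Lemma~\ref{lem:BV}, there are sets $\omega_n$ and rigid motions $\rho_n$ with
\[
|\omega_n|+\int_{Q'\setminus\omega_n}\big(|\nabla z_n-\nabla\rho_n|^2+|z_n-\rho_n|^2\big)\dx=o(t_n).
\]
As $|z_n-\id|\le Ct_n$, it follows that $|\nabla\rho_n-\Id|^2=o(t_n)$. On $\{|v_n|\le K\}$ we have $|A_n|\le|\nabla z_n-\Id|+f_n$, and $A_n$ is bounded on $\omega_n$. With \eqref{eq:ann} we obtain
\[
\int_{Q'\cap\{|v_n|\le2K\}}|A_n|^2\dx=o(t_n).
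\]
Given $\xi\in\R^d$, take $\Phi\in C^2_c(B_{2K})$ with $\Phi(p)=\frac12(p\cdot\xi)^2$ on $B_K$. Passing to the limit in \eqref{eq:id}, we find $\int(v\cdot\xi)\partial_\xi\varphi\dx=-\int\varphi\,\mathsf G\xi\cdot\xi\dx$ for all $\varphi\in C^1_c(Q')$.
\end{proof}

\begin{proposition}[Nonlinear Korn-Poincar\'e inequality]\label{prop:KP}
For every $\zeta\in(0,1)$ there are $\theta_\zeta,C_\zeta>0$ with the following property. Let $Q$ be a cube of side $r$, let $\ell>0$, and let $y\in GSBV^2(Q)$ satisfy
\[
\Hd(J_y)\le\theta_\zeta r^{d-1},\qquad\int_Q\dist^2(\nabla y,SO(d))\dx\le\ell^2|Q| .
\]
Then there is a rigid motion $\rho$ such that $|\{|y-\rho|>C_\zeta r\ell\}|\le\zeta|Q|$.
\end{proposition}

\begin{proof}
By scaling, let $r=1$. If the claim fails, there are $y_n$ and $\ell_n>0$ with $\Hd(J_{y_n})\to0$, $\|f_n\|_{L^2}\le\ell_n$, and
\[
t_n:=\inf\big\{s>0\colon|\{|y_n-\rho|>s\}|\le\zeta\text{ for some rigid motion }\rho\big\}\ge n\ell_n .
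\]
Let $F_n(x,z):=\int_{[x,z]}f_n\,{\rm d}\mathcal H^1$, so that $\|F_n\|_{L^1(Q\times Q)}\le C\ell_n$. By \eqref{eq:slice}, for all $(x,z)\in Q\times Q$ outside a set of vanishing measure,
\begin{equation}\label{eq:pair}
|y_n(x)-y_n(z)|\le|x-z|+F_n(x,z).
\end{equation}

\step{Step 1: $t_n\to0$.}
By \eqref{eq:pair}, Fubini's theorem, and Chebyshev's inequality, $y_n$ is within distance $C(1+\ell_n)$ of a constant outside a set of measure $\zeta$. Hence $n\ell_n\le t_n\le C(1+\ell_n)$, and so $\ell_n\to0$. Using \eqref{eq:pair} again, we find $b_n$ with $|\{|y_n-b_n|>2\sqrt d\}|\to0$. Let $T\in C^1_c(\R^d;\R^d)$ be the identity on $B_{2\sqrt d}$. For $z=T(y_n-b_n)$, the right-hand side in Lemma~\ref{lem:BV} tends to zero. Thus $y_n-\rho_n\to0$ in measure for suitable rigid motions $\rho_n$, that is, $t_n\to0$.

\step{Step 2: Compactness.}
Composing $y_n$ with a rigid motion, we may assume that $v_n=(y_n-\id)/t_n$ satisfies $|\{|v_n|>2\}|\le\zeta$. Note that $\|f_n\|_{L^2}/t_n\to0$. Let $\pi(p):=p/(1+|p|)$. Along a subsequence, the images of Lebesgue measure under $x\mapsto(x,\pi(v_n(x)))$ converge weakly$^*$ to a measure $\lambda={\rm d}x\otimes\lambda_x$ on $\overline Q\times\overline{B_1}$. The function $m(x):=\lambda_x(B_1)$ satisfies $\int_Qm\dx\ge1-\zeta$.

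For $X\in C^1_c(Q;\R^d)$, Lemma~\ref{lem:chain} gives
\[
\limsup_n\Big|\int_Q\psi_{\eta,\delta}(|v_n|)\Div X\dx\Big|\le C_X\eta,
\]
with $C_X$ independent of $\delta$ and $\eta$. Letting $\delta\to\infty$ and then $\eta\to0$, we get $\int m\Div X\dx=0$. Thus $m$ is a positive constant.

Next, \eqref{eq:pair} implies $(v_n(x)-v_n(z))\cdot(x-z)\le|x-z|F_n(x,z)/t_n$, and the right-hand side tends to zero in $L^1$. We divide by $(1+|v_n(x)|)(1+|v_n(z)|)$ and pass to the limit. This gives
\begin{equation}\label{eq:mono}
\big((1-|q|)p-(1-|p|)q\big)\cdot(x-z)\le0\qquad\text{for all }(x,p),(z,q)\in\supp\lambda .
\end{equation}
Suppose that $(x,p)\in\supp\lambda$ with $x$ in the open cube $Q$ and $|p|=1$. As $m>0$, for a.e.\ $z$ there is $q\in B_1$ with $(z,q)\in\supp\lambda$. Then \eqref{eq:mono} gives $p\cdot(x-z)\le0$ for a.e.\ $z\in Q$, which is impossible.

Therefore the set $\{(x,-\pi^{-1}(p))\colon(x,p)\in\supp\lambda,\ x\in Q\}$ is bounded over compact subsets of $Q$. By \eqref{eq:mono} it is monotone, and hence single-valued over a.e.\ $x$, see \cite[Theorem~2.2]{AA}. So $\lambda_x$ is a Dirac mass for a.e.\ $x$, and $v_n\to v\in L^\infty_{\rm loc}(Q;\R^d)$ in measure.

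\step{Step 3: Conclusion.}
Lemma~\ref{lem:strain}, applied on smaller cubes with $\mathsf G=0$, shows that $v(x)=Sx+b$ with $S$ skew. The rigid motions $\rho_n(x)=e^{t_nS}x+t_nb$ then satisfy $(y_n-\rho_n)/t_n\to0$ in measure. This contradicts the definition of $t_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}{\rm(i)}]
We use a subdivision into good and bad cubes, as in \cite{CC19}. Write $y_n=y_{\eps_n}$ and $t_n=\eps_n$, so that $\|f_n\|_{L^2}\le C\eps_n$ and $\Hd(J_{y_n})\le C$.

\step{Step 1: Local rigid motions.}
Consider the grid of cubes $q$ of side $r=2^{-k}$. Let $q^*$ be the concentric cube of side $3r$, and let $\zeta_0:=3^{-d}/4$. Call $q$ \emph{good} if $q^*\subset\Omega'$ and $\Hd(J_{y_n}\cap q^*)\le\theta_{\zeta_0}(3r)^{d-1}$. At most $Cr^{1-d}$ cubes meeting $\Omega'$ are not good. For good $q$ let
\[
\ell_{q,n}:=1+\frac1{\eps_n}\Big(\frac1{|q^*|}\int_{q^*}f_n^2\dx\Big)^{1/2},\qquad\text{so that}\quad\sum_q|q|\,\ell_{q,n}^2\le C .
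\]
Proposition~\ref{prop:KP} gives rigid motions $\rho_{q,n}$ such that $a_{q,n}:=(\rho_{q,n}-\id)/\eps_n$ satisfies $|v_n-a_{q,n}|\le Cr\ell_{q,n}$ on $q^*$, outside a set of measure $|q|/4$. If two good cubes $q,q'$ touch, both estimates hold on half of $q$. Hence
\begin{equation}\label{eq:nb}
\|a_{q,n}-a_{q',n}\|_{L^\infty(q)}\le Cr(\ell_{q,n}+\ell_{q',n}).
\end{equation}

We pass to a diagonal subsequence such that the following holds for each $k$. The family of good cubes is eventually independent of $n$, and $\ell_{q,n}\to\ell_q$. Moreover, for each good $q$, either $a_{q,n}$ converges to an affine map $a_q$, or $\|a_{q,n}\|_{L^\infty(q)}\to\infty$. In the first case we call $q$ \emph{finite}, and $a_q$ is an infinitesimal rigid motion. In the second case we call $q$ \emph{divergent}, and $|a_{q,n}|\to\infty$ in measure. By \eqref{eq:nb}, good cubes that touch are of the same type.

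\step{Step 2: Construction of the limit.}
Call $q$ \emph{inner} if it is good and all cubes touching it are good. Let $(\varphi_q)_q$ be a smooth partition of unity with $\supp\varphi_q\subset q^*$ and $|\nabla\varphi_q|\le C/r$. Define $u_k:=\sum_{q'}\varphi_{q'}a_{q'}$ on finite inner cubes, $u_k:=ke_1$ on divergent inner cubes, and $u_k:=0$ elsewhere. On a finite inner cube $q$, \eqref{eq:nb} gives
\[
\frac1r|u_k-a_q|+|e(u_k)|\le C\sum_{q'\subset q^*}\ell_{q'} .
\]
The jump set of $u_k$ lies on the boundaries of the cubes that are not inner, and there are at most $Cr^{1-d}$ of these. Thus $\|e(u_k)\|_{L^2}+\Hd(J_{u_k})\le C$. By Theorem~\ref{th:CC}, a subsequence of $(u_k)_k$ converges in measure to some $u\in GSBD^2_\infty(\Omega')$.

\step{Step 3: Convergence.}
Fix $\zeta\in(0,\zeta_0)$. In this step $C'$ may depend on $\zeta$. Apart from cubes of total volume at most $C'r$, every cube $q$ is inner and satisfies $\Hd(J_{y_n}\cap q^*)\le\theta_\zeta(3r)^{d-1}$. On such a cube we apply Proposition~\ref{prop:KP} with $\zeta$, and compare the resulting rigid motion with $\rho_{q,n}$ as in \eqref{eq:nb}. We obtain $|v_n-a_{q,n}|\le C'r\ell_{q,n}$ on $q$, outside a set of measure $3^d\zeta|q|$. Summing over $q$ and using Step~2, we get
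\[
\limsup_n{\rm d}(v_n,u_k)\le C\zeta+C'2^{-k}+C/k .
\]
Letting $k\to\infty$ and then $\zeta\to0$ shows that $v_n\to u$ in measure. Since $v_n=h$ on $\Omega_D$, we have $u\in\mathcal S_0$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}(ii) and of Theorem~\ref{th:contact}}\label{sec:low}

We treat the surface and the bulk energy separately. In this section $t_n=\eps_n\to0$.

\begin{proposition}[Surface energy]\label{prop:surf}
Let $U$ be open and bounded, and let $y_n\in GSBV^2(U)$. Assume that $v_n\to u\in GSBD^2_\infty(U)$ in measure and that $(f_n/\eps_n)_n$ is equiintegrable. Then $\liminf_n\Hd(J_{y_n})\ge\Hd(J_u)$. If all $y_n$ satisfy {\rm(CN)}, then
\[
\liminf_{n\to\infty}\Hd(J_{y_n})\ge\int_{J_u}g([u],\nu_u)\dH .
\]
\end{proposition}
\begin{proof}
We may assume that the lower limit is a finite limit, that the restrictions of $\Hd$ to $J_{y_n}$ converge weakly$^*$ to a measure $\mu$, and that $f_n/\eps_n\rightharpoonup F$ in $L^1(U)$. At $\Hd$-a.e.\ $x_0\in J_u$, the map $u$ has one-sided limits $a^+\ne a^-$, which we label so that $a^-$ is finite, and $r^{1-d}\int_{x_0+B_r}F\dx\to0$ as $r\to0$.

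Fix such a point and $r_j\to0$. The maps $x\mapsto(y_n(x_0+r_jx)-x_0)/r_j$ have the displacement $v_n(x_0+r_jx)$ with respect to the parameter $t=\eps_n/r_j$. If $n=n_j\to\infty$ fast enough, they satisfy the assumptions of Proposition~\ref{prop:cell}, and their jump sets in $B_1$ have measure at most $r_j^{1-d}\mu(x_0+\overline{B_{r_j}})+1/j$. Hence the lower $(d-1)$-dimensional density of $\mu$ at $x_0$ is at least $1$, and it is at least $g([u](x_0),\nu_u(x_0))$ under (CN). The claim follows from \cite[Theorem~2.56]{AFP}.
\end{proof}

\begin{proposition}[Bulk energy]\label{prop:bulk}
If $y_n\in GSBV^2(\Omega')$, $\sup_n\mathcal F_{\eps_n}(y_n)<\infty$, and $y_n\to u\in GSBD^2_\infty(\Omega')$, then
\[
\liminf_{n\to\infty}\frac1{\eps_n^2}\int_{\Omega'\setminus V_u}W(\nabla y_n)\dx\ge\int_{\Omega'}\tfrac12\mathcal Q(e(u))\dx .
\]
\end{proposition}
\begin{proof}
Along a subsequence realizing the lower limit, $G_n/\eps_n\rightharpoonup\mathsf G$ in $L^2$, and the measures $E\mapsto\Hd(J_{y_n}\cap E)+\eps_n^{-2}\int_Ef_n^2\dx$ converge weakly$^*$ to some $\mu$.

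\step{Step 1: Identification of the strain.}
By Theorem~\ref{th:CCS}, a.e.\ $x_0\in\Omega'\setminus V_u$ is a density point of $\Omega'\setminus V_u$ at which $u^\circ$ is approximately differentiable. We may also assume that $x_0$ is an $L^2$-Lebesgue point of $\mathsf G$ and that $\mu(x_0+B_r)=O(r^d)$. On the unit cube centered at the origin, consider the maps
\[
x\mapsto x+\eps_n\frac{v_n(x_0+rx)-u(x_0)}r .
\]
As $n\to\infty$ and then $r\to0$, their displacements converge in measure to $\nabla u(x_0)x$, and the measure of their jump sets tends to zero. The fields $G_n(x_0+r\,\cdot)/\eps_n$ stay bounded in $L^2$ in this iterated limit and converge weakly to $\mathsf G(x_0)$. Lemma~\ref{lem:strain}, applied to a diagonal sequence, gives $\sym\mathsf G(x_0)=e(u)(x_0)$.

\step{Step 2: Taylor expansion.}
Lemma~\ref{lem:rot} with $\delta=1$ and $|c|=K+1$ shows that $\int_{U'\cap\{|v_n|\le K\}}|A_n|^2\dx=O(\eps_n)$ for all $K>0$ and $U'\Subset\Omega'$. Hence $R_n\to\Id$ in measure on $\Omega'\setminus V_u$. Let $\chi_n$ be the indicator function of $\{f_n\le\sqrt{\eps_n}\}\setminus V_u$. Then $\chi_nR_n^TG_n/\eps_n\rightharpoonup\chi_{\Omega'\setminus V_u}\mathsf G$ in $L^2$. By frame indifference $W(\nabla y_n)=W(\Id+R_n^TG_n)$, and so
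\[
\frac1{\eps_n^2}\int_{\Omega'\setminus V_u}W(\nabla y_n)\dx\ge\int_{\Omega'}\tfrac12\mathcal Q\big(\chi_nR_n^TG_n/\eps_n\big)\dx-o(1).
\]
We conclude by the convexity of $\mathcal Q$ and Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}{\rm(ii)}]
We may assume that the energies are bounded. Then $f_n/\eps_n$ is bounded in $L^2$, hence equiintegrable, and we add Propositions~\ref{prop:surf} and~\ref{prop:bulk}. Without (CN), the same argument gives the lower bound in Theorem~\ref{th:free}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:contact}]
For every matrix $F$ we have $\dist(\Id+F,SO(d))\le|\sym F|+C|F|^2$. Hence $f_\eps/\eps\le|e(u_\eps)|+C\eps|\nabla u_\eps|^2$, which is equiintegrable. By Theorem~\ref{th:CC} and the convergence of the energies, $\limsup_\eps\Hd(J_{u_\eps})\le\Hd(J_u)$. Proposition~\ref{prop:surf} now shows that $g([u],\nu_u)=1$ holds $\Hd$-a.e.\ on $J_u$, which is (CC).
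\end{proof}

\section{Proof of Theorem~\ref{th:main}(iii)}\label{sec:up}

Let $\mathcal E''(u)$ be the infimum of $\limsup_\eps\mathcal E_\eps(y_\eps)$ over all sequences $y_\eps\in\mathcal S^{\rm CN}_\eps$ with $y_\eps\to u$. By a diagonal argument, the infimum is attained and $\mathcal E''$ is lower semicontinuous with respect to ${\rm d}$. In view of (ii), it suffices to prove the following: given $u\in\mathcal S_0$ and $\eta\in(0,1)$, there is $u'$ with
\begin{equation}\label{eq:goal}
{\rm d}(u,u')\le C\eta,\qquad\mathcal E''(u')\le\mathcal E(u)+C\eta,
\end{equation}
where $C$ may depend on $u$ but not on $\eta$.

\step{Step 1: The set at infinity.}
Let $V:=V_u\subset\Omega$. We construct an open set $O\subset\R^d$ with
\begin{equation}\label{eq:O}
\begin{gathered}
|(O\cap\Omega)\triangle V|\le\eta,\qquad\Hd\big((\Omega'\cap\partial^*V)\setminus O\big)\le\eta,\\
\Per(O\cap\Omega;\Omega')\le\Per(V;\Omega')+\eta .
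\end{gathered}
\end{equation}
Extend $\chi_V$ from $\Omega'$ to a function in $BV(\R^d)$ whose derivative does not charge $\partial\Omega'$. Let $\chi_j$ be its mollifications with radial kernels. By the coarea formula and Fatou's lemma, there is $s\in(0,\frac12)$ such that, along a subsequence, $O_j:=\{\chi_j>s\}$ satisfies $\Per(O_j;\Omega')\to\Per(V;\Omega')$. We have $\chi_{O_j}\to\chi_V$ in $L^1(\Omega')$, and $\chi_j\to\frac12$ at $\Hd$-a.e.\ point of $\Omega'\cap\partial^*V$. Moreover,
\[
\Per(O_j\cap\Omega;\Omega')\le\Per(O_j;\Omega')+\Per(\Omega;\Omega')-\Per(O_j\cup\Omega;\Omega'),
\]
and $\liminf_j\Per(O_j\cup\Omega;\Omega')\ge\Per(\Omega;\Omega')$. So $O=O_j$ satisfies \eqref{eq:O} for large $j$.

Let $\mathcal K:=\overline{\Omega'}\setminus O$, and define
\[
I(w):=\int_{\Omega'}\tfrac12\mathcal Q(e(h+w))\dx+\kappa\int_{J_w\cap\mathcal K}g([w],\nu_w)\dH .
\]
The map $w:=u^\circ-h$ vanishes on $\Omega_D$, and \eqref{eq:O} gives
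\begin{equation}\label{eq:I}
I(w)+\kappa\Per(O\cap\Omega;\Omega')\le\mathcal E(u)+C\eta .
\end{equation}
In Steps 2--4 we modify $w$ without renaming it. Each modification is arbitrarily small in measure on $\Omega'$, keeps $w=0$ on $\Omega_D$, and increases $I(w)$ by an arbitrarily small amount.

\step{Step 2: Reduction to bounded $SBV^2$-functions.}
Let $\omega=\tilde\omega\cup\hat\omega$ be given by Theorem~\ref{th:CCS}. It has small perimeter, hence small volume. We replace $w$ by $w\chi_{\Omega'\setminus\omega}\in GSBV^2(\Omega')$. New jumps appear only on $\partial^*\omega$, and the remaining old jumps keep their traces.

By the coarea formula for $|w|$, there are levels $s\to\infty$ with $\Hd(\Omega'\cap\partial^*\{|w|>s\}\setminus J_w)\to0$. The part of $J_w$ where a trace has modulus at least $s$ also has vanishing measure. We may therefore replace $w$ by $w\chi_{\{|w|\le s\}}\in SBV^2\cap L^\infty$. Finally, by local reflections we extend $w$ to a compactly supported function in $SBV^2(\R^d;\R^d)\cap L^\infty$ with $\Hd(J_w\cap\partial\Omega')=0$.

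\step{Step 3: Detaching from the Dirichlet boundary.}
We arrange that $w=0$ near $\overline{\Omega_D}$. By \eqref{eq:edge}, the compact set $N$ is contained in a finite union $N_0$ of open balls with small total perimeter. We set $w=0$ on $N_0$. The compact set $(\overline{\Omega_D}\cap\partial\Omega')\setminus N_0$ does not meet $\overline\Omega$. Multiplying $w$ by a smooth cut-off equal to $1$ near $\overline\Omega$, we make $w$ vanish near this set without changing it on $\Omega'$.

Next, cover the compact set $\partial_D\Omega\setminus N_0\subset\Omega'$ by finitely many sets $\{\varphi_i>0\}$. Here $\varphi_i\in C_c^\infty(\Omega';[0,1])$ is supported in a cylinder in which $\Omega$ is a Lipschitz subgraph with upward direction $\xi_i$. Let $\Psi_s$ be the composition of the maps $\id+s\varphi_i\xi_i$. For small $s>0$, it is a diffeomorphism that equals the identity outside a compact subset of $\Omega'$. It maps $\Omega_D$ into $\Omega_D$. A point of $\partial_D\Omega$ is either mapped into $\Omega_D$, or it lies in $N_0$ and is fixed. Hence $w\circ\Psi_s$ vanishes near $\overline{\Omega_D}$.

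As $s\to0$, we have $\Psi_s\to\id$ in $C^1$. So $w\circ\Psi_s\to w$ and $\nabla(w\circ\Psi_s)\to\nabla w$ in $L^2$. Since $\mathcal K$ is closed and $g(a,\cdot)$ is continuous, a change of variables gives $\limsup_{s\to0}I(w\circ\Psi_s)\le I(w)$. We replace $w$ by $w\circ\Psi_s$.

\step{Step 4: Polyhedral cracks.}
We call a pair $(w,\Sigma)$ \emph{polyhedral} if $\Sigma$ is a compact subset of a finite union of hyperplanes, $w\in W^{2,\infty}(\R^d\setminus\Sigma;\R^d)$, and $\overline{\Omega_D}$ has a neighborhood that does not meet $\Sigma$ and on which $w=0$. A point of $\Sigma$ is \emph{regular} if it lies on only one of the hyperplanes, and then $\nu$ denotes the normal of that hyperplane. Almost every point of $\Sigma$ is regular. Near a regular point, $w$ is of class $W^{2,\infty}$ on both sides, so $[w]$ is continuous on the hyperplane. For polyhedral pairs we understand $I(w)$ with $\Sigma$ in place of $J_w$; recall that $g(0,\nu)=2$.

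Take a ball $U$ containing $\overline{\Omega'}\cup\supp w$. Let $\varphi\in C_c^\infty(U\setminus\overline{\Omega_D};[0,1])$ be equal to $1$ near $\supp w$, and let $F:=\supp\varphi\setminus{\rm int}\{\varphi=1\}$. We apply Theorem~\ref{th:CT} with
\[
\phi(x,a,b,\nu)=\chi_{\mathcal K}(x)g(a-b,\nu)+2\chi_F(x).
\]
The pairs $(\varphi w_k,\overline{J_{w_k}}\cap\supp\varphi)$ are polyhedral, and $\varphi w_k\to w$ and $\nabla(\varphi w_k)\to\nabla w$ in $L^2$. As $J_w\cap F=\emptyset$, we get $\limsup_kI(\varphi w_k)\le I(w)$. We may thus assume that $(w,\Sigma)$ is polyhedral, that \eqref{eq:I} holds, and that ${\rm d}(h+w,u^\circ)\le\eta$.

\step{Step 5: Sawtooth cracks.}
Let $g_0(a,\nu):=1$ if $a\cdot\nu>0$, and $g_0(a,\nu):=2$ otherwise. We modify $(w,\Sigma)$ so that \eqref{eq:I} holds with $g_0$ in place of $g$.

Let $T$ be the set of regular points of $\Sigma\cap\mathcal K$ at which $g([w],\nu)\ne g_0([w],\nu)$. At $x\in T$ we have $a:=[w](x)\ne0$ and $a\cdot\nu\le0$, and the penetration angle satisfies $\alpha<\frac\pi3$. Write $\nu=n(\alpha)$, where $n(s):=\cos s\,\tau-\sin s\,a/|a|$ and $\tau\perp a$ is a unit vector. For small $\vartheta>0$, put $n_1:=n(-\vartheta)$ and $n_2:=n(\frac\pi3)$. Then $a\cdot n_1>0$, $n_1\cdot\nu>0$, $n_2\cdot\nu>0$, and
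\[
\nu=\lambda_1n_1+\lambda_2n_2,\qquad\lambda_1=\frac{\sin(\frac\pi3-\alpha)}{\sin(\frac\pi3+\vartheta)},\quad\lambda_2=\frac{\sin(\alpha+\vartheta)}{\sin(\frac\pi3+\vartheta)} .
\]
As $\vartheta\to0$, the sum $\lambda_1+2\lambda_2$ tends to $\cos\alpha+\sqrt3\sin\alpha$. We fix $\vartheta$ such that $\lambda_1+2\lambda_2\le g(a,\nu)+\eta$. On the hyperplane through $x$ there is a periodic, piecewise affine function $\varsigma\ge0$ of one variable whose graph has the normals $n_1$ and $n_2$, with areas $\lambda_1$ and $\lambda_2$ per unit base area.

Every sufficiently small closed $(d-1)$-cube $S$ in this hyperplane, centered at $x$, consists of regular points at which $[w]\cdot n_1>0$ and $|g([w],\nu)-g(a,\nu)|\le\eta$. In particular $S\subset\Sigma$. By Vitali's theorem we select finitely many disjoint cubes $S_i$ of this kind with $\Hd(T\triangle\bigcup_iS_i)\le\eta$.

We replace each $S=S_i$ by the graph over $S$, in direction $\nu$, of
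\[
\varsigma_k(z):=\min\{\varsigma(kz)/k,\ \dist(z,\partial S)\},
\]
where $\partial S$ is the relative boundary of $S$. Between $S$ and the graph, we replace $w$ by a fixed $W^{2,\infty}$-extension of $w$ from the side below $S$. For large $k$ this gives polyhedral pairs $(w_k,\Sigma_k)$, and $w_k\to w$ and $\nabla w_k\to\nabla w$ in $L^2$. The functions $\varsigma_k$ are uniformly Lipschitz and agree with $\varsigma(k\,\cdot)/k$ outside a strip of width $O(1/k)$. On the facets with normal $n_1$ we have $[w_k]\cdot n_1>0$ for large $k$. So the integral of $g_0$ over the graph is at most $(\lambda_1+2\lambda_2)\Hd(S)+o(1)$. Summing over the cubes, we obtain
\[
\limsup_k\int_{\Sigma_k\cap\mathcal K}g_0([w_k],\nu)\dH\le\int_{\Sigma\cap\mathcal K}g([w],\nu)\dH+C\eta .
\]
We replace $(w,\Sigma)$ by $(w_k,\Sigma_k)$ with $k$ large.

\step{Step 6: Ejection.}
Let $\Sigma_+$ be the relatively open set of regular points of $\Sigma$ at which $[w]\cdot\nu>0$. The set $\Sigma_0:=(\Sigma\cap\mathcal K)\setminus\Sigma_+$ is compact and lies in finitely many hyperplanes. Hence $\omega_s:=\{\dist(\cdot,\Sigma_0)<s\}$ satisfies $|\omega_s|\le(2\Hd(\Sigma_0)+o(1))s$ as $s\to0$. By the coarea formula, we can fix $s$ with
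\[
|\omega_s|\le\eta,\qquad\overline{\omega_s}\cap\overline{\Omega_D}=\emptyset,\qquad\Per(\omega_s;\R^d)\le2\Hd(\Sigma_0)+\eta .
\]
Let $V':=(O\cup\omega_s)\cap\Omega$, let $b\in\R^d$ satisfy $|b|>1+\operatorname{diam}\Omega'$, and define
\[
y_\eps:=\id+\eps(h+w)\ \text{ on }\Omega'\setminus V',\qquad y_\eps:=\id+b\ \text{ on }V'.
\]
Then $y_\eps\in\mathcal S_\eps\cap GSBV^2_2(\Omega')$. Moreover $y_\eps\to u'$, where $u':=h+w$ off $V'$ and $u':=\infty$ on $V'$, and ${\rm d}(u,u')\le C\eta$.

Up to $\Hd$-null sets and for small $\eps$, the map $y_\eps$ jumps on all of $\Omega'\cap\partial^*V'$. Elsewhere, $y_\eps$ and $\nabla y_\eps$ can jump only at points of $\Sigma_+\cap\mathcal K$ where $V'$ has density zero, and $y_\eps$ does jump at these points. Hence $J_{\nabla y_\eps}\subset J_{y_\eps}$ and
\begin{align*}
\Hd(J_{y_\eps})&\le\Per(O\cap\Omega;\Omega')+2\Hd(\Sigma_0)+\Hd(\Sigma_+\cap\mathcal K)+\eta\\
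&=\Per(O\cap\Omega;\Omega')+\int_{\Sigma\cap\mathcal K}g_0([w],\nu)\dH+\eta .
\end{align*}
The second-gradient term is $O(\eps^{2-2\beta})$. As $\nabla(h+w)$ is bounded, the elastic energy converges to $\int_{\Omega'\setminus V'}\frac12\mathcal Q(e(h+w))\dx$. By \eqref{eq:I} and Step~5, we conclude that $\limsup_\eps\mathcal E_\eps(y_\eps)\le\mathcal E(u)+C\eta$.

\step{Step 7: Ciarlet-Ne\v{c}as condition.}
For small $\eps$ we have $\det\nabla y_\eps>0$, and the images of $V'$ and $\Omega'\setminus V'$ are disjoint. It remains to show that $y_\eps$ is injective on $\Omega'\setminus(V'\cup\Sigma)$. Suppose that, along a sequence $\eps\to0$, there are points $x_\eps\ne x_\eps'$ in this set with
\begin{equation}\label{eq:inj}
x_\eps-x'_\eps+\eps\big((h+w)(x_\eps)-(h+w)(x'_\eps)\big)=0 .
\end{equation}
As $h+w$ is bounded, we may assume that both points converge to the same $x_0\in\overline{\Omega'}$. Recall that $h$ is Lipschitz on $\Omega'$. If $x_0\notin\Sigma$, then $w$ is Lipschitz near $x_0$, and \eqref{eq:inj} is impossible for small $\eps$.

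If $x_0\in\Sigma$, then $x_0\notin\overline{\Omega_D}$, so $x_\eps\in\Omega$ for small $\eps$. Thus $x_\eps$, and hence $x_0$, lies outside the open set $O\cup\omega_s$. It follows that $x_0\in\Sigma_+$. Near $x_0$, the set $\Sigma$ is then a hyperplane and $w$ is Lipschitz on each side of it. So $x_\eps$ and $x_\eps'$ lie on opposite sides, say $(x_\eps-x'_\eps)\cdot\nu>0$. But then
\[
\big((h+w)(x_\eps)-(h+w)(x'_\eps)\big)\cdot\nu\to[w](x_0)\cdot\nu>0,
\]
which contradicts \eqref{eq:inj}. Hence $y_\eps\in\mathcal S^{\rm CN}_\eps$ for small $\eps$. This proves \eqref{eq:goal} and completes the proof of Theorem~\ref{th:main}. \qed

\begin{proof}[Proof of Theorem~\ref{th:free}]
Compactness and the lower bound were proved in Sections~\ref{sec:comp} and~\ref{sec:low}. For the upper bound, carry out Steps 1--4 above with $g\equiv1$, and define $y_\eps$ as in Step~6 with $V':=O\cap\Omega$. Then $\Hd(J_{y_\eps})\le\Per(O\cap\Omega;\Omega')+\Hd(\Sigma\cap\mathcal K)$, and we conclude by \eqref{eq:I}.
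\end{proof}

\end{document}
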